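\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\begin{document}

\title{\bf On the net charge of a molecule with arbitrarily many nuclei}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the ionization problem for the many-body Coulomb Hamiltonian
when the number of nuclei is unrestricted. We prove that a bound
molecule with $M$ nuclei of bounded charge has a net charge, positive
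or negative, of order at most $\sqrt M$. This is the scaling of
Rayleigh's limit for a charged drop. It holds both for moving nuclei
and in the Born--Oppenheimer approximation with optimized nuclear
positions. In the latter setting we also prove asymptotic neutrality
without any assumption on the composition: for bound molecules with at
least two nuclei, the ratio of the number of electrons to the total
nuclear charge tends to one as that charge grows, uniformly in the
number of nuclei and in their individual charges. The proofs carry the
cutting argument of the liquid drop model over to quantum mechanics.
\end{abstract}

\section{Introduction}

The ionization problem asks how far from neutral a bound system of
electrons and nuclei can be. By a theorem of Lieb, Sigal, Simon and
Thirring \cite{LSST}, a single nucleus of large charge $Z$ binds at
most $Z+o(Z)$ electrons. Here we ask whether neutrality persists when
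the nuclear charge is divided among {\em arbitrarily many} nuclei. We
consider $N$ electrons at points $x_i\in\R^3$ and $M$ nuclei at points
$R_k\in\R^3$, with charges $Z_k\ge1$ and masses $m_k$. In suitable
units the Hamiltonian is
\begin{align}\label{H}
H=-\sum_{i=1}^N\Delta_{x_i}-\sum_{k=1}^M\frac1{m_k}\Delta_{R_k}
+\sum_{a<b}\frac{q_aq_b}{|y_a-y_b|},
\end{align}
where $y_a$ runs through the positions of all the particles and
$q_a\in\{-1,Z_1,\dots,Z_M\}$ through their charges. We write
\[
Z:=\sum_kZ_k,\qquad Z_{\max}:=\max_kZ_k,\qquad Q:=Z-N .
\]

For atoms, the finiteness of the number of bound electrons goes back
to Ruskai and Sigal \cite{Ru82,Si}, and rates in the theorem of
\cite{LSST} were found in \cite{FS,SSS}. For molecules, Lieb
\cite{L84} proved that $N<2Z+M$. A recent preprint \cite{OAI} proves
the ionization conjecture $N\le Z+CM$, with a universal $C$, for
nuclei held at arbitrary fixed positions (see \cite{CW,Wu} for
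molecular density functionals). Positive molecular ions were
considered in \cite{Ru89}. Asymptotic neutrality of stable molecules
in the Born--Oppenheimer approximation was established by Solovej
\cite{So} for two heavy nuclei, and by Ruskai and Solovej \cite{RS}
for a fixed number of them.

None of these results gives neutrality for a large piece of ordinary
matter, in which the $Z_k$ stay bounded and $M$ grows. As far as we
know, it has been open even whether $N/M\to1$ for bound clusters of
hydrogen. No estimate valid for arbitrary fixed nuclei can decide
this, since $M$ protons held far apart bind $2M$ electrons in the form
of ${\rm H}^-$ ions. One has to use that a highly charged molecule can
undergo {\em fission}.

For a classical drop this mechanism was identified by Rayleigh
\cite{Ray}, whose limiting charge is proportional to the square root
of the volume. Kn\"upfer and Muratov \cite{KM} turned fission into a
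non-existence proof that makes no assumption about the shape. They cut
a planar drop along a line and move the two pieces apart. The cost is
paid only on the cut, while the entire long-range repulsion between
the pieces is gained. Together with a linear bound on the energy, this
excludes minimizers of large mass. Lu and Otto \cite{LO} obtained
related results in three dimensions. Frank, Killip and Nam \cite{FKN}
observed that averaging over all cutting planes turns the Coulomb
kernel into a constant, and a smooth version of that device was
applied to density functionals in \cite{FNV}.

We show that the same idea works for \eqref{H}. Our first result is
the bound $|Q|\le CZ_{\max}\sqrt M$. Our second result is that
$Q=o(Z)$ for all bound Born--Oppenheimer molecules with $M\ge2$,
whatever their composition.

In outline, the argument runs as follows. A wave function cannot be
cut sharply, so each particle near the plane is assigned to a side at
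random. Averaging over the planes then produces $Q^2$, together with
an error in which charges of both signs interact. We write this error
as an average of Coulomb energies of subsystems. It is therefore
controlled by the stability of matter, which takes the place of the
linear energy bound in \cite{KM}. Cutting through a nucleus that
carries a finite fraction of $Z$ is too expensive. We show that such
nuclei are isolated on the Thomas--Fermi scale, and we then use only
the planes that avoid them.

Several finer questions remain open. We do not claim that the exponent
$1/2$ is optimal, since the emission of single ions may limit the
charge of a compact cluster further. We do not know whether the factor
$Z_{\max}$ can be dropped when $M\ge2$. The second result comes without
a rate, and we have not proved it for moving nuclei.

Section \ref{s:state} contains the precise statements. In Section
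\ref{s:prelim} we derive the cutting inequality, and in Section
\ref{s:non} we deduce the bound on the net charge. Section \ref{s:sep}
treats the separation of heavy nuclei, and Section \ref{s:neutral}
completes the proof of asymptotic neutrality.

\section{Statement of results}\label{s:state}

The electrons are fermions with two spin states. Let $X$ be the set of
all the particles. We consider two settings.
\begin{itemize}
\item[(M)] {\em Moving nuclei.} Here $1\le m_k<\infty$, and $E(X)$ is
the bottom of the spectrum of $H$. The molecule is called {\em bound}
if $E(X)$ is an eigenvalue after removal of the center of mass. We
regard the eigenfunction $\Psi$ as a translation invariant function,
normalized modulo translations. Identical nuclei may be treated as
bosons, as fermions or as distinguishable particles.
\item[(BO)] {\em Born--Oppenheimer nuclei.} Here all $m_k=\infty$, and
$E(X)$ is the infimum, over distinct positions $R_1,\dots,R_M$, of the
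bottom of the spectrum of $H$. The molecule is called {\em bound} if
the infimum is attained and is an eigenvalue at the optimal positions.
We then fix these positions and a normalized eigenfunction $\Psi$.
\end{itemize}
The energy $E(A)$ of a subsystem $A\subset X$ is defined in the same
way. Placing subsystems far apart shows that
\begin{align}\label{sub}
E(X)\le E(A)+E(X\setminus A),\qquad E(A)\le0 .
\end{align}
We do not require the first inequality to be strict, so ground states
at the dissociation threshold are included.

Our first theorem excludes binding when the net charge is large.

\begin{theorem}[Bound on the net charge]\label{t:charge}
There is a universal $C>0$ such that every bound molecule, in either
setting, satisfies
\begin{align}\label{main}
Q^2\le\sum_{k=1}^MZ_k^2+C\,Z_{\max}^{2/3}\,Z .
\end{align}
\end{theorem}

\noindent One-electron ions show that the coefficient of the first
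term cannot be lowered. Since the right-hand side of \eqref{main} is at
most $CZ_{\max}Z$, we obtain the following consequence.

\begin{corollary}[Neutrality of large molecules]\label{c:large}
Every bound molecule, in either setting, satisfies
\[
|Q|\le CZ_{\max}\sqrt M,\qquad
\Big|\frac NZ-1\Big|\le C\Big(\frac{Z_{\max}}Z\Big)^{1/2},
\]
with a universal $C>0$.
\end{corollary}

\noindent For hydrogen clusters this reads $|N-M|\le C\sqrt M$. The
corollary gives neutrality unless some nucleus carries a finite
fraction of the total charge. The next theorem removes that exception
in the Born--Oppenheimer setting.

\begin{theorem}[Asymptotic neutrality for every composition]
\label{t:neutral}
For every $\eps>0$ there is $Z_0=Z_0(\eps)$ such that every bound
molecule in the setting {\rm(BO)} with $M\ge2$ and $Z\ge Z_0$ satisfies
\[
|Z-N|\le\eps Z .
\]
\end{theorem}

\noindent The threshold $Z_0$ depends neither on $M$ nor on the ratios
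of the charges. The theorem covers, for instance, a heavy nucleus bound
to a single proton, or a few heavy nuclei immersed in a comparable
amount of light matter. The assumption $M\ge2$ is necessary, because a
single atom can be ionized at will.

\begin{remark}
If all the nuclei have the same charge, Corollary \ref{c:large} gives
$|Q|\le CZ/\sqrt M$. Suppose in addition that we are in the setting
{\rm(BO)} and that removing an electron strictly raises the energy.
Combining this with the bound $N-Z\le CM$ of \cite{OAI} then yields
$N-Z\le CZ^{2/3}$, uniformly in $M$. We make no other use of
\cite{OAI}.
\end{remark}

\section{Preliminaries}\label{s:prelim}

Unless stated otherwise, $C$ denotes a universal constant and
$\langle\cdot\rangle$ the expectation in $\Psi$. We write
\[
v_f:=f*|x|^{-1},\qquad D(f):=\tfrac12\int fv_f .
\]
H\"older's inequality gives
\begin{align}\label{pot}
\|v_f\|_\infty\le C\|f\|_1^{1/6}\|f\|_{5/3}^{5/6},\qquad
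|v_f(x)-v_f(y)|\le C\|f\|_{5/3}|x-y|^{1/5}.
\end{align}

We use the two ingredients of the Lieb--Thirring proof of the
stability of matter \cite{LT,L76}. The first is that an operator
$0\le\gamma\le1$ on $L^2(\R^3;\mathbb C^2)$ with density $\rho_\gamma$
satisfies
\begin{align}\label{LT}
\tr(-\Delta\gamma)\ge K\int\rho_\gamma^{5/3},\qquad
\tr(-\Delta-W)\gamma\ge-C\int W_+^{5/2},
\end{align}
with a universal $K>0$. The second follows from Teller's no-binding
theorem. For $0\le f\in L^1\cap L^{5/3}$, distinct points $p_j$,
charges $z_j>0$ and $\eps>0$,
\begin{align}\label{teller}
\eps\int f^{5/3}-\sum_jz_jv_f(p_j)+D(f)
+\sum_{i<j}\frac{z_iz_j}{|p_i-p_j|}\ge-\frac C\eps\sum_jz_j^{7/3}.
\end{align}
The argument of \cite{LT} applies to any subsystem, in the following
form.

\begin{lemma}\label{l:local}
Fix the nuclei, and consider an electronic state with density
$\rho\in L^{5/3}$. Let $W_B$ be the Coulomb energy of the particles
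lying in a Borel set $B\subset\R^3$. Then, for every $\eps>0$, the
expectation of $W_B$ is at least
\[
-2\eps\int_B\rho^{5/3}
-\frac C\eps\Big(\int_B\rho+\sum_{R_k\in B}Z_k^{7/3}\Big).
\]
\end{lemma}

\begin{proof}
Let $f=\rho1_B$. Apply \eqref{teller} with unit charges at the
positions of the electrons in $B$, and take the expectation. The second
term becomes $-2D(f)$. Then apply \eqref{teller} to the nuclei in $B$.
When the two inequalities are added, the terms $D(f)$ cancel.
\end{proof}

We now define the cut. A pair $(\omega,t)\in S^2\times\R$ represents
the plane $\{\omega\cdot x=t\}$, and $d\omega$ is the uniform
probability measure on $S^2$. Let $\Pi\subset S^2\times\R$ be a Borel
set of {\em admitted} planes. In the setting (M) we always admit all
planes. Given $\ell>0$, let $\theta$ be the continuous function that
equals $0$ on $(-\infty,-\ell]$, equals $\pi/2$ on $[\ell,\infty)$ and
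is affine in between. Let $S,S'$ be independent random variables with
distribution function $\sin^2\theta$. They take values in
$[-\ell,\ell]$, where their density is
$\frac\pi{4\ell}\cos\frac{\pi s}{2\ell}$. We set
\begin{align}\label{w}
w(x,y):=\frac2{|x-y|}\,\mathbb E\int_\Pi
1\{t\text{ lies between }\omega\cdot x-S\text{ and }
\omega\cdot y-S'\}\,d\omega\,dt .
\end{align}

The next lemma is the quantum counterpart of the cutting inequality of
\cite{KM}, averaged as in \cite{FKN,FNV}.

\begin{lemma}\label{l:cut}
For a bound molecule we have
\begin{align}\label{cut}
\Big\langle\sum_{a\ne b}q_aq_b\,w(y_a,y_b)\Big\rangle
\le\frac{\pi^2}{2\ell}\,n_\Pi,
\end{align}
where $n_\Pi$ is the expected number of particles of finite mass that
lie within distance $\ell$ of an admitted plane.
\end{lemma}

\begin{proof}
For $A\subset X$ let
\[
\chi_A:=\prod_{a\in A}\sin\theta(\omega\cdot y_a-t)
\prod_{b\notin A}\cos\theta(\omega\cdot y_b-t).
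\]
Then $\sum_A\chi_A^2=1$ and
$\sum_A|\nabla_a\chi_A|^2=\theta'(\omega\cdot y_a-t)^2$. From now on
$A$ is different from $\varnothing$ and $X$. Define
\[
F_A:=\Big(\int_\Pi\chi_A^2\,d\omega\,dt\Big)^{1/2},\qquad
I_A:=\sum_{a\in A,\,b\notin A}\frac{q_aq_b}{|y_a-y_b|}.
\]
We have $\sum_AF_A^2\le\diam\{y_a\}+2\ell$. By the Cauchy--Schwarz
inequality, each $F_A$ is Lipschitz and
\begin{align}\label{grad}
\sum_A|\nabla_aF_A|^2\le\int_\Pi\theta'(\omega\cdot y_a-t)^2
\,d\omega\,dt\le\frac{\pi^2}{8\ell}.
\end{align}
The integral vanishes unless $y_a$ is within distance $\ell$ of an
admitted plane. In the setting (M), each $F_A$ is translation
invariant.

Let $\tau_r:=\min\{1,(2-\diam\{y_a\}/r)_+\}$ and $F:=\tau_rF_A$. Testing
the equation $H\Psi=E(X)\Psi$ with $F^2\Psi$ gives
\begin{align}\label{ims}
(F\Psi,(H-E(X))F\Psi)=\sum_am_a^{-1}\langle|\nabla_aF|^2\rangle,
\end{align}
where $m_a=1$ for electrons. The function $F\Psi$ has the correct
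permutation symmetry within $A$ and within $X\setminus A$. On such
functions $H\ge E(A)+E(X\setminus A)+I_A\ge E(X)+I_A$, by \eqref{sub}.
Hence the left-hand side of \eqref{ims} is at least
$\langle F^2I_A\rangle$.

The sum of $\chi_A^2$ over the sets $A$ that separate $a$ from $b$ is
the probability of the event in \eqref{w} with $x=y_a$, $y=y_b$.
Therefore
\[
\sum_AF_A^2I_A=\frac14\sum_{a\ne b}q_aq_b\,w(y_a,y_b).
\]
We sum \eqref{ims} over $A$ and let $r\to\infty$. Since
$0\le w\le1+4\ell/|x-y|$, dominated convergence applies to the
interaction terms. The cutoff does not contribute to the gradient
terms in the limit, because $\sum_AF_A^2|\nabla\tau_r|^2=O(1/r)$. Now
\eqref{cut} follows from \eqref{grad} and $m_a\ge1$.
\end{proof}

To compute $w$ when all planes are admitted, we use a decomposition
into balls of the kind introduced in \cite{FL,HS}. For a ball $B$ of
diameter $s$, recall that
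\[
\frac{|B\cap(B+x)|}{|B|}=b\Big(\frac{|x|}s\Big),\qquad
b(r):=(1-r)_+^2\Big(1+\frac r2\Big).
\]

\begin{lemma}\label{l:kernel}
If all planes are admitted, there is a positive measure $\nu$ on
$(0,\infty)$, of total mass at most $4\ell$, such that
\begin{align}\label{dec}
w(x,y)=1+\frac1{|x-y|}\int b\Big(\frac{|x-y|}s\Big)\,d\nu(s).
\end{align}
\end{lemma}

\begin{proof}
Let $r=|x-y|$ and $T=|S-S'|$. Since $\omega\cdot(x-y)$ is uniformly
distributed on $[-r,r]$, we find $w=1+G(r)/r$, where
\[
G(r)=\mathbb E\Big[(2T-r)1_{\{r\le T\}}+\frac{T^2}r1_{\{r>T\}}\Big].
\]
The expression in brackets is $C^1$ in $r$, and $G$ and $G'$ vanish at
infinity. If $f$ is the density of $T$, then
\[
G''(r)=2r^{-3}\,\mathbb E\big[T^21_{\{T<r\}}\big]
=2\int_0^1u^2f(ru)\,du .
\]
The function $f$ is non-increasing, because a convolution of even
unimodal densities is unimodal. So $G''(r)/r$ decreases to zero, and
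there is a positive measure $\nu$ with
$G''(r)=3r\int_r^\infty s^{-3}d\nu(s)$. Since $b''(r)=3r1_{\{r<1\}}$,
integrating twice from infinity gives $G(r)=\int b(r/s)\,d\nu(s)$. The
mass of $\nu$ is $G(0)=2\,\mathbb ET\le4\ell$.
\end{proof}

\section{Non-existence of bound states for large net charge}
\label{s:non}

By Lemma \ref{l:kernel}, the error caused by the finite width of the
cut is an average of local Coulomb energies. Such averages are familiar
from \cite{CLY,GS}, and Lemma \ref{l:local} bounds them from below.

\begin{proof}[Proof of Theorem \ref{t:charge}]
Put $Y:=\sum_kZ_k^{7/3}$, and let $\rho$ be the electron density. In
the setting (M) we first condition on the positions of the nuclei
(modulo translations), let $\rho$ be the conditional density, and
average over the nuclei afterwards.

We start with the energy bound. Using $E(X)\le0$, \eqref{LT} and Lemma
\ref{l:local} with $B=\R^3$ and $\eps=K/4$, we obtain
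\begin{align}\label{kin}
\int\rho^{5/3}\le C(N+Y).
\end{align}
Next we admit all planes. By \eqref{dec},
\[
\sum_{a\ne b}q_aq_b\,w(y_a,y_b)=Q^2-N-\sum_kZ_k^2
+2\int\frac{d\nu(s)}{|B_{s/2}|}\int_{\R^3}W_{B_{s/2}(\xi)}\,d\xi .
\]
We apply Lemma \ref{l:local} with $\eps=1$ in each ball and integrate
in $\xi$ and $s$. In view of \eqref{kin}, the expectation of the last
term is at least $-C\ell(N+Y)$. Since $n_\Pi\le N+M\le N+Z$, Lemma
\ref{l:cut} gives
\[
Q^2\le\sum_kZ_k^2+N+C\ell(N+Y)+C\,\frac{N+Z}\ell .
\]
Optimizing in $\ell$, we arrive at
\begin{align}\label{opt}
(N-Z)^2\le\sum_kZ_k^2+C(N+Z)^{1/2}(N+Y)^{1/2}.
\end{align}
If $N\ge2Z$, then \eqref{opt} and $Y\le Z^{7/3}$ imply
$N^2\le C(Z^2+N+N^{1/2}Z^{7/6})$. So in all cases
\begin{align}\label{NZ}
N\le CZ .
\end{align}
Inserting \eqref{NZ} and $Z\le Y\le Z_{\max}^{4/3}Z$ into \eqref{opt}
proves \eqref{main}.
\end{proof}

\section{Separation of heavy nuclei}\label{s:sep}

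For the rest of the paper we work in the setting (BO) with $M\ge2$.
Then $N\ge1$, since bare nuclei do not bind. We measure lengths in units
of $h:=Z^{-1/3}$, keeping the notation $x_i,R_k$, and set
\[
z_k:=\frac{Z_k}Z,\qquad\m:=\sum_kz_k\delta_{R_k},\qquad
\n:=\frac1Z\sum_i\delta_{x_i},\qquad
U(\m):=\sum_{k<l}\frac{z_kz_l}{|R_k-R_l|}.
\]
In these units $H=Z^{4/3}\HH_N(\m)$, where
\[
\HH_n(\m):=\sum_{i=1}^n\big(-h^2\Delta_i-v_\m(x_i)\big)
+\frac1Z\sum_{i<j}\frac1{|x_i-x_j|}+ZU(\m).
\]
We denote the bottom of its spectrum by $\EE_n(\m)$. We use the same
notation, with the same $Z$, for every finite positive combination $\m$
of point masses of total mass at most one. The symbol $o(1)$ refers to
$Z\to\infty$ and is uniform in the number, the charges and the
positions of the nuclei.

The Thomas--Fermi functional and its two ground state energies are
\begin{gather*}
\mathcal F_\m(\sigma):=\tfrac35(3\pi^2)^{2/3}\int\sigma^{5/3}
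-\int v_\m\sigma+D(\sigma)+U(\m),\qquad\sigma\ge0,\\
e(\lambda,\m):=\min_{\int\sigma\le\lambda}\mathcal F_\m(\sigma),\qquad
\mathcal G_\mu(\m):=\min_\sigma\Big(\mathcal F_\m(\sigma)
+\mu\int\sigma\Big).
\end{gather*}
We need the following facts from \cite{LS,L81}. For every $\mu\ge0$ the
second problem has a unique minimizer $\sigma$, and
\begin{align}\label{TF}
\sigma=\frac1{3\pi^2}(\varphi-\mu)_+^{3/2},\qquad
\varphi:=v_\m-v_\sigma\ge0,\qquad\int\sigma\le\m(\R^3).
\end{align}
For $\lambda>0$, the minimizer of the first problem is of this form for
some $\mu\ge0$ with $\mu(\lambda-\int\sigma)=0$. Finally, Teller's
lemma states that, at fixed $\mu$, the potential $\varphi$ does not
decrease at any point when nuclear charge is added.

Comparison with $\sigma=0$ and \eqref{pot} show that
$\|\sigma\|_{5/3}\le C$ and that
$e(0,\m)-e(\lambda,\m)\le C\lambda^{1/3}$. As $e$ is convex and
non-increasing in $\lambda$, it is H\"older continuous in $\lambda$,
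uniformly in $\m$. For our molecule, $\sigma,\varphi,\mu$ will denote
the solution with $\lambda=N/Z$.

The next lemma is Lieb's coherent state argument \cite[Section V]{L81}.
We include it to show that the errors do not depend on $M$.

\begin{lemma}\label{l:TF}
\begin{itemize}
\item[(i)] If $n\ge\lambda Z-1$, then
$Z^{-1}\EE_n(\m)\le e(\lambda,\m)+o(1)$.
\item[(ii)] Let $\m$ belong to a bound molecule, and let $\Phi$ be a
ground state of $\HH_n(\m)$ with $n\in\{N-1,N\}$ and with density
$\rho_\Phi$. Then for every fixed $g\in C_c^\infty(\R^3)$, uniformly
over its translates,
\begin{align}\label{conv}
\Big\langle\Big|\int g\,d\n-\int g\sigma\Big|^2\Big\rangle_\Phi=o(1),
\qquad\|v_{\rho_\Phi/Z}-v_\sigma\|_\infty=o(1).
\end{align}
\end{itemize}
\end{lemma}

\begin{proof}
Fix a radial probability density supported in $B_1$ with a smooth
square root, and let $\eta$ be its rescaling to $B_s$, where
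$s=h^{1/2}$. By Newton's theorem and Minkowski's inequality,
\begin{align}\label{smear}
\|v_\m-v_\m*\eta\|_{5/2}\le Cs^{1/5}.
\end{align}
Let $P_{p,x}$ be the projection onto $e^{ip\cdot y/h}\eta^{1/2}(y-x)$,
tensored with the identity in spin. With respect to
$(2\pi h)^{-3}dp\,dx$, the integrals of $P_{p,x}$, $|p|^2P_{p,x}$ and
$W(x)P_{p,x}$ are $1$, $-h^2\Delta+Ch^2s^{-2}$ and $W*\eta$,
respectively.

For (i) we may assume $\lambda\le n/Z$, by the continuity of $e$. Let
$\tilde\sigma$ be the minimizer for $e(\lambda,\m)$, and let $\gamma$
be the integral of $P_{p,x}$ over $|p|^3\le3\pi^2\tilde\sigma(x)$. Then
$0\le\gamma\le1$, and $\gamma$ has density $Z\tilde\sigma*\eta$. By
Lieb's variational principle \cite{L81v}, the Hartree--Fock energy of
$\gamma$ is an upper bound for $\EE_n(\m)$; unused electrons are placed
at infinity. We drop the exchange term and use \eqref{smear} and
$D(\tilde\sigma*\eta)\le D(\tilde\sigma)$. This proves (i), with the
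error $C(h^2s^{-2}+s^{1/5})$.

For (ii), the energy of $\Phi$ without the term $ZU$ is non-positive.
Hence \eqref{pot}, \eqref{LT} and \eqref{NZ} give
\begin{align}\label{apriori}
\|\rho_\Phi/Z\|_{5/3}+\|v_{\rho_\Phi/Z}\|_\infty\le C.
\end{align}
By Newton's theorem,
\begin{align*}
\frac1{Z^2}\sum_{i<j}\frac1{|x_i-x_j|}
&\ge D(\n*\eta)-\frac C{Zs}\\
&=D(\n*\eta-\sigma)+\int v_\sigma*\eta\,d\n-D(\sigma)-\frac C{Zs}.
\end{align*}
If $\gamma_\Phi$ is the one-particle density matrix of $\Phi$, it
follows from \eqref{smear} and \eqref{apriori} that
\begin{align*}
\frac{\EE_n(\m)}Z\ge{}&\frac1Z\tr(-h^2\Delta-\varphi*\eta+\mu)
\gamma_\Phi-\mu\frac nZ-D(\sigma)+U(\m)\\
&+\langle D(\n*\eta-\sigma)\rangle_\Phi-o(1).
\end{align*}
Since $0\le\gamma_\Phi\le1$, the first term is, up to $o(1)$, at least
\[
-\frac2{(2\pi)^3}\iint(\varphi(x)-\mu-|p|^2)_+\,dp\,dx
=\tfrac35(3\pi^2)^{2/3}\int\sigma^{5/3}-\int(\varphi-\mu)\sigma .
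\]
Using $\mu\int\sigma=\mu N/Z\ge\mu n/Z$, we conclude that
\[
Z^{-1}\EE_n(\m)\ge e(N/Z,\m)
+\langle D(\n*\eta-\sigma)\rangle_\Phi-o(1).
\]
Together with (i), this gives
$\langle D(\n*\eta-\sigma)\rangle_\Phi=o(1)$.

The first assertion in \eqref{conv} now follows from
$|\int gf|^2\le C\|\nabla g\|_2^2D(f)$ and
$\|g-g*\eta\|_\infty=o(1)$. For the second, let
$f=\rho_\Phi*\eta/Z-\sigma$, so that $D(f)=o(1)$ by convexity. The mean
of $v_f$ over a ball of radius $r$ is at most $C(D(f)/r)^{1/2}$ in
absolute value. By the H\"older bound in \eqref{pot},
\[
\|v_{\rho_\Phi/Z}-v_\sigma\|_\infty
\le C(D(f)/r)^{1/2}+Cr^{1/5}+Cs^{1/5},
\]
and we let $r\to0$ slowly.
\end{proof}

We next show that nuclear charge cannot be screened completely within a
bounded distance. Fix a smooth radial function $0\le g\le1$ with $g=1$
on $B_1$ and $g=0$ outside $B_2$. We write $g_r:=g((\cdot-x_0)/r)$,
where the center $x_0$ will be clear from the context.

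\begin{lemma}\label{l:pos}
For $\delta>0$ and $\Lambda\ge1$ there are $c,t_0>0$, depending only on
$\delta$ and $\Lambda$, such that every solution of \eqref{TF}, with
any $\m$ and any $\mu\ge0$, has the following properties.
\begin{itemize}
\item[(i)] If $\m(B_\Lambda(x_0))\ge\delta$, then $\varphi\ge c$ in
$B_\Lambda(x_0)$.
\item[(ii)] If in addition $\m=\m'+t\delta_{x_0}$ with $\m'(\{x_0\})=0$
and $0\le t\le t_0$, then $v_{\m'}(x_0)-v_\sigma(x_0)\ge c/2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u:=\min\{\varphi,1\}$. The open set $\{\varphi<1\}$ contains no
nuclei, and there $\Delta\varphi=4\pi\sigma\le\varphi$. Thus $u$ is a
continuous non-negative supersolution of $-\Delta+1$. By the mean value
inequality for this operator,
\[
\inf_{B_\Lambda(x_0)}u\ge c(\Lambda)\int_Bu,\qquad
B:=B_{2\Lambda}(x_0).
\]
On the other hand,
$\varphi+\varphi^{3/2}\le2u^{1/4}(1+\varphi)^{3/2}$. Testing
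$-\Delta\varphi=4\pi(\m-\sigma)$ with $g_\Lambda$ therefore gives
\[
\delta\le C\int_B(\varphi+\varphi^{3/2})
\le C\Big(\int_Bu\Big)^{1/4}\Big(\int_B(1+v_\m)^2\Big)^{3/4}.
\]
The last integral is bounded in terms of $\Lambda$, which proves (i).

For (ii), average $\varphi=v_{\m'}+t|x-x_0|^{-1}-v_\sigma$ over
$\partial B_r(x_0)$ with $r<1$. Since $v_{\m'}$ is superharmonic, (i)
and \eqref{pot} give
\[
v_{\m'}(x_0)-v_\sigma(x_0)\ge c-t/r-Cr^{1/5}.
\]
It remains to choose first $r$ and then $t_0$ small.
\end{proof}

That Teller's theorem pushes heavy nuclei apart is the idea behind
\cite{So,RS}. We need a version that also expels nuclei whose charge is
negligible compared with $Z$.

\begin{proposition}\label{p:sep}
For all $\delta>0$ and $\Lambda\ge1$ there is $Z_*(\delta,\Lambda)$
such that, in a bound molecule with $Z\ge Z_*$, every ball $B$ of
radius $\Lambda$ with $\m(B)\ge\delta$ contains exactly one nucleus.
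\end{proposition}

\begin{proof}
Suppose that $B$ contains at least two nuclei, and let $R_k$ be one of
smallest charge among them. Then $\m':=\m-z_k\delta_{R_k}$ satisfies
$\m'(B_{2\Lambda}(R_k))\ge\delta/2$. Let $c,t_0$ be given by Lemma
\ref{l:pos} for $\delta/2$ and $2\Lambda$.

Assume first that $z_k\le t_0$. Removing the bare nucleus cannot lower
the energy, by \eqref{sub}. Using $\Psi$ as a trial state for
$\HH_N(\m')$, we obtain
$v_{\m'}(R_k)-v_{\rho_\Psi/Z}(R_k)\le0$. For large $Z$ this contradicts
\eqref{conv} and Lemma \ref{l:pos}(ii).

Assume now that $z_k>t_0$, and fix any $\mu'\ge0$. Let $\sigma_t$ and
$\hat\sigma_t$ be the minimizers for
$\mathcal G_{\mu'}(\m'+t\delta_{R_k})$ and
$\mathcal G_{\mu'}(t\delta_{R_k})$. These two energies are minima of
affine functions of $t$. They are therefore concave, with
supergradients $v_{\m'}(R_k)-v_{\sigma_t}(R_k)$ and
$-v_{\hat\sigma_t}(R_k)$. Hence
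\begin{align}\label{gap}
\mathcal G_{\mu'}(\m)-\mathcal G_{\mu'}(\m')
-\mathcal G_{\mu'}(z_k\delta_{R_k})
=\int_0^{z_k}(v_{\m'}-v_{\sigma_t}+v_{\hat\sigma_t})(R_k)\,dt
\ge\frac{ct_0}2 .
\end{align}
Indeed, the integrand is non-negative by Teller's lemma, and it is at
least $c/2$ for $t\le t_0$ by Lemma \ref{l:pos}(ii).

Let $\lambda=N/Z$, and let $e_*$ be the minimum of
$e(\lambda_1,\m')+e(\lambda_2,z_k\delta_{R_k})$ over
$\lambda_1+\lambda_2\le\lambda$. This is a convex problem with
$\lambda>0$, so it has a Lagrange multiplier $\mu'\ge0$. By
\eqref{gap},
\[
e_*=\mathcal G_{\mu'}(\m')+\mathcal G_{\mu'}(z_k\delta_{R_k})
-\mu'\lambda\le\mathcal G_{\mu'}(\m)-\mu'\lambda-\frac{ct_0}2
\le e(\lambda,\m)-\frac{ct_0}2 .
\]
By \eqref{sub} and Lemma \ref{l:TF}(i), we have
$Z^{-1}\EE_N(\m)\le e_*+o(1)$. For large $Z$ this contradicts the lower
bound $Z^{-1}\EE_N(\m)\ge e(\lambda,\m)-o(1)$ obtained in the proof of
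Lemma \ref{l:TF}.
\end{proof}

\section{Asymptotic neutrality for arbitrary composition}
\label{s:neutral}

Consider a sequence of bound molecules with $M\ge2$ and $Z\to\infty$.
Given $\delta>0$, we call a nucleus {\em heavy} if $z_k\ge\delta$, and
{\em light} otherwise. We label the nuclei so that
$z_1\ge z_2\ge\dots$. Passing to a subsequence once $\delta$ has been
chosen, we may assume that the heavy nuclei are $R_1,\dots,R_J$, with
$J\le1/\delta$ fixed. By Proposition \ref{p:sep},
\begin{align}\label{far}
\min_{k\ne j}|R_k-R_j|\to\infty\qquad\text{for }j\le J.
\end{align}

Given $L\ge2$, we call $B_L(R_j)$, $j\le J$, the $j$-th {\em core}. We
denote by $Q_j$ the total charge in it, which depends on the positions
of the electrons. We admit the planes whose distance from every heavy
nucleus exceeds $L+1$, and we cut with a width $\ell\le1$, measured in
the present units. As $w$ is scale invariant, \eqref{cut} becomes
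\begin{align}\label{cut2}
\Big\langle\sum_{a\ne b}q_aq_b\,w(y_a,y_b)\Big\rangle
\le\frac C{\ell h}\,N_{\rm out},
\end{align}
where $N_{\rm out}$ is the expected number of electrons outside the
cores.

\begin{lemma}\label{l:avoid}
We have $0\le w(x,y)\le1+4\ell/|x-y|$, and $w(x,y)=0$ if $x$ and $y$
lie in the same core. Moreover, with
$r_j:=\max\{|x-R_j|,|y-R_j|\}$,
\begin{align}\label{w1}
|w(x,y)-1|\le\frac{4\ell}{|x-y|}
+8\sum_{j\le J}\Big(\frac{L+1}{r_j}\Big)^{1/2}.
\end{align}
\end{lemma}

\begin{proof}
The first two assertions follow from \eqref{w}, since
$|S|,|S'|\le\ell\le1$. Replacing $S$ and $S'$ by zero changes $w$ by at
most $4\ell/|x-y|$. After this replacement, the planes that are omitted
because of $R_j$ would contribute at most
\[
2\int_0^1\min\Big\{1,\frac{L+1}{|x_u-R_j|}\Big\}\,du
\le2\int_0^1\Big(\frac{L+1}{|x_u-R_j|}\Big)^{1/2}du,\qquad
x_u:=x+u(y-x).
\]
If $|x-y|\le r_j/2$, then $|x_u-R_j|\ge r_j/2$. Otherwise
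$|x_u-R_j|\ge|u-u_0|r_j/2$ for some $u_0\in\R$. Both cases give
\eqref{w1}.
\end{proof}

The rest of the proof depends on the chemical potential $\mu$. If
$\mu\to0$, large cores are almost neutral, and we speak of the
{\em screened} regime. If $\mu$ stays away from zero, every core
carries a positive charge of order $Z$, and we speak of the
{\em ionized} regime.

\begin{proposition}[Neutrality in the screened regime]\label{p:scr}
If $\mu\to0$, then $Q/Z\to0$.
\end{proposition}

\begin{proof}
It suffices to consider a subsequence along which $Q/Z$ converges. Fix
$\delta$, $L$ and $L'>L$, and take $\ell=h$.

We first count the electrons near a heavy nucleus. Let $r$ be fixed,
and let $g_r$ be centered at $R_j$ with $j\le J$. By \eqref{TF} we have
$0\le\varphi\le\mu+C\sigma^{2/3}$. So \eqref{far} and H\"older's
inequality give, for large $Z$,
\[
\Big|z_j-\int g_r\sigma\Big|
=\frac1{4\pi}\Big|\int\varphi\,\Delta g_r\Big|\le C\mu r+\frac Cr .
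\]
We use this with $r=L/2$ and $r=L'$, noting that
$g_{L/2}\le1_{B_L(R_j)}\le1_{B_{L'}(R_j)}\le g_{L'}$. Let $N_{\rm sh}$
be the number of electrons in the shells
$B_{L'}(R_j)\setminus B_L(R_j)$, $j\le J$. Then \eqref{conv} yields
\begin{align}\label{shell}
\langle Q_j^2\rangle\le\Big(\frac C{L^2}+o(1)\Big)Z^2,\qquad
\langle N_{\rm sh}\rangle\le\Big(\frac{CJ}L+o(1)\Big)Z .
\end{align}
Also, since $E(X)\le0$, the Coulomb repulsion is bounded by the
attraction. By \eqref{apriori} this gives
\begin{align}\label{abs}
\Big\langle\sum_{a\ne b}\frac{|q_aq_b|}{|y_a-y_b|}\Big\rangle\le CZ^2 .
\end{align}

Because $w$ vanishes within each core, we have the identity
\[
Q^2=\sum_{a\ne b}q_aq_b\,w(y_a,y_b)+\sum_{j\le J}Q_j^2
+\sum_{a\text{ outside the cores}}q_a^2
+{\sum_{a\ne b}}'q_aq_b\big(1-w(y_a,y_b)\big),
\]
where the prime excludes the pairs lying in the same core. By
\eqref{cut2}, the expectation of the first term is at most $CZ^{5/3}$.
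The third term is at most $\delta Z^2+N$. For a pair in the last sum,
either $r_j\ge L'$ for all $j\le J$, or one of the two particles is an
electron in a shell. By Lemma \ref{l:avoid}, \eqref{NZ} and
\eqref{abs}, the expectation of this sum is at most
\[
CZ\langle N_{\rm sh}\rangle+CJ(L/L')^{1/2}Z^2+ChZ^2 .
\]
Together with \eqref{shell} and $J\le1/\delta$, we obtain
\[
\lim\frac{Q^2}{Z^2}\le\delta
+\frac C\delta\Big(\frac1L+\Big(\frac L{L'}\Big)^{1/2}\Big).
\]
Now let $L'\to\infty$, then $L\to\infty$, and finally $\delta\to0$.
\end{proof}

In the ionized regime errors of order $o(Z^2)$ are too large, since the
repulsion to be detected may be that between one core and one proton.
We therefore need an estimate for the electrons outside the cores that
is accurate at the level of a single particle.

\begin{proposition}[Non-existence in the ionized regime]\label{p:ion}
Let $\mu_0,\delta_0\in(0,1]$. There is no sequence of bound molecules
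with $M\ge2$, $Z\to\infty$, $\mu\ge\mu_0$ and $z_1\ge\delta_0$.
\end{proposition}

\begin{proof}
Suppose there is such a sequence. The constants $c_0$, $I$, $L$ and
$C_*$ below depend only on $\mu_0$ and $\delta_0$. The threshold
$\delta\le\delta_0$ is chosen at the end, in terms of these constants.

{\em Step 1: the cores are charged.} Let $r_0:=2/\mu_0$. Since
$\varphi\le v_\m$, the density $\sigma$ vanishes at all points whose
distance from the nuclei exceeds $r_0/2$. For $j\le J$ put
\[
\kappa_j:=z_j-\int_{B_{r_0/2}(R_j)}\sigma .
\]
By \eqref{far} and Newton's theorem, the mean of $\varphi$ over
$\partial B_{r_0}(R_j)$ is $\kappa_j/r_0+o(1)$. Lemma \ref{l:pos}(i)
provides $c_0>0$ with $\varphi\ge c_0$ in $B_{2r_0}(R_1)$, and a
positive lower bound depending also on $\delta$ near the other heavy
nuclei. Hence, for large $Z$,
\begin{align}\label{kappa}
\kappa_1\ge c_0,\qquad\kappa_j\ge c(\delta,\mu_0)>0\quad(j\le J).
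\end{align}
If $L\ge r_0$, then \eqref{conv} and
$g_{L/2}\le1_{B_L(R_j)}\le g_L$ show that
\begin{align}\label{Qj}
\big\langle|Q_j/Z-\kappa_j|^2\big\rangle=o(1).
\end{align}

{\em Step 2: the ionization energy is large.} We claim that, for large
$Z$,
\begin{align}\label{ion}
\EE_{N-1}(\m)-\EE_N(\m)\ge I:=c_0/2 .
\end{align}
Since $\mu>0$, we have $N\le Z$. By Zhislin's theorem \cite{Zh}, which
gives a ground state whenever the number of electrons is less than
$Z+1$, the operator $\HH_{N-1}(\m)$ has a ground state $\Phi$. By
\eqref{conv}, its density has mass $o(Z)$ in a fixed neighborhood of
the shell $\{r_0<|x-R_1|<2r_0\}$, on which $\sigma=0$. Let
$s:=2\pi hc_0^{-1/2}$, so that $s^3$ is of order $1/Z$. Averaging over
the shell, we find a point $x_0$ in it with
\[
\int_{B_{2s}(x_0)}\rho_\Phi=o(1).
\]
Let $\tau:=\min\{1,(|x-x_0|/s-1)_+\}$ and
$\tilde\Phi:=\Phi\prod_i\tau(x_i)$. Then $\|\tilde\Phi\|=1-o(1)$ and, as
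in \eqref{ims},
\[
\big(\tilde\Phi,(\HH_{N-1}-\EE_{N-1})\tilde\Phi\big)
\le h^2\int\rho_\Phi|\nabla\tau|^2=o(1).
\]
To $\tilde\Phi/\|\tilde\Phi\|$ we add an electron in the Dirichlet
ground state of $B_s(x_0)$. The supports are disjoint, so
antisymmetrization does not change the energy. The new electron has
kinetic energy $\pi^2h^2/s^2=c_0/4$. By Newton's theorem,
$|\tilde\Phi|\le|\Phi|$, \eqref{conv} and \eqref{apriori}, its
potential energy is at most
\[
-v_\m(x_0)+\|\tilde\Phi\|^{-2}v_{\rho_\Phi/Z}(x_0)
=-\varphi(x_0)+o(1)\le-c_0+o(1).
\]
This proves \eqref{ion}.

{\em Step 3: few electrons lie outside the cores.} We fix
$L:=\max\{r_0,16/I\}$ and use an exponential weight in the manner of
Agmon \cite{Ag}. Let $d(x)$ be the distance from $x$ to the heavy
nuclei, and set
\[
\alpha:=\sqrt I/4,\qquad\beta:=e^{-\alpha L/(2h)},\qquad
\xi:=\big(e^{-\alpha(L-d)_+/h}-\beta\big)_+ .
\]
Then $\xi=0$ where $d\le L/2$, and for large $Z$ we have $\xi\ge1/2$
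where $d\ge L$. Moreover,
\[
h^2|\nabla\xi|^2\le\tfrac I8(\xi^2+\beta^2),\qquad\beta^2N=o(1).
\]
Let $\gamma$ and $\rho$ be the density matrix and the density of
$\Psi$. We apply \eqref{ims} with $F=\xi(x_i)$. On functions that are
antisymmetric in the other electrons, \eqref{ion} and the positivity of
the electron repulsion give
$\HH_N-\EE_N\ge-h^2\Delta_i-v_\m(x_i)+I$. Summing over $i$, we get
\[
\tr\big(-h^2\Delta-v_\m+\tfrac78I\big)\xi\gamma\xi\le o(1).
\]

Let $Z'$ be the total charge of the light nuclei, and let
\[
W(x):=\sum_{k>J,\ |x-R_k|<L}\frac{z_k}{|x-R_k|}.
\]
On the support of $\xi$ we have $v_\m\le W+2/L\le W+I/8$. By
Proposition \ref{p:sep}, for large $Z$ the light nuclei in any ball of
radius $L$ have total $\m$-mass less than $\delta$. Jensen's inequality
therefore gives
\[
\int W^{5/2}\le\delta^{3/2}\sum_{k>J}z_k\int_{B_L}|x|^{-5/2}dx
=8\pi L^{1/2}\delta^{3/2}\frac{Z'}Z .
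\]
By \eqref{LT} and $h^{-3}=Z$, we also have
$\tr(-h^2\Delta-2W)\xi\gamma\xi\ge-CZ\int W^{5/2}$. It follows that
\[
\int\xi^2\rho\,\big(W+\tfrac34I\big)\le CL^{1/2}\delta^{3/2}Z'+o(1),
\]
and hence
\begin{align}\label{out}
N_{\rm out}\le\Theta:=\int_{\{d\ge L\}}\rho\,(1+v_\m)
\le C_*\delta^{3/2}Z'+o(1).
\end{align}

{\em Step 4: the cut.} We use \eqref{cut2} with $\ell=1$, so that its
right-hand side is at most $Z\Theta$ for large $Z$. On the left-hand
side we distinguish four kinds of pairs.
\begin{itemize}
\item[a)] Pairs within one core contribute zero.
\item[b)] Pairs of light nuclei, and pairs of electrons of which at
least one is outside the cores, contribute non-negative amounts.
\item[c)] Pairs formed by a nucleus and an electron outside the cores
contribute at least $-2Z\int_{\{d\ge L\}}\rho(1+4v_\m)\ge-8Z\Theta$.
\item[d)] In the remaining pairs, one particle is in a core and the
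other is either in a different core or is a light nucleus. For these
$w=1+o(1)$ uniformly, by \eqref{far} and \eqref{w1}.
\end{itemize}
Using \eqref{NZ}, \eqref{Qj} and \eqref{out}, we arrive at
\[
Z^2\sum_{\substack{j,j'\le J\\ j\ne j'}}
\big(\kappa_j\kappa_{j'}+o(1)\big)
+2ZZ'\sum_{j\le J}\big(\kappa_j+o(1)\big)
\le9C_*\delta^{3/2}ZZ'+o(Z).
\]
Choose $\delta$ so that $9C_*\delta^{3/2}\le c_0$. By \eqref{kappa},
the inequality then forces $J=1$ for large $Z$, and $Z'=o(1)$. Every
nucleus has charge at least one, so eventually $Z'=0$. This contradicts
$M\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:neutral}]
If the theorem fails, there are $\eps\in(0,1)$ and a sequence of bound
molecules with $M\ge2$, $Z\to\infty$ and $|Q|>\eps Z$. By Theorem
\ref{t:charge} we have $\eps^2\le z_1+CZ^{-1/3}$, so $z_1\ge\eps^2/2$
for large $Z$. Along a subsequence, either $\mu\to0$ or $\mu$ is
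bounded away from zero. The first alternative is excluded by
Proposition \ref{p:scr}, and the second by Proposition \ref{p:ion}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, {\em Lectures on exponential decay of solutions
of second-order elliptic equations}, Princeton University Press, 1982.

\bibitem{CW} L. Chen and Y. Wu, A complete resolution of the ionization
conjecture in molecular Thomas--Fermi--Dirac--von Weizs\"acker theory,
arXiv:2610.09997.

\bibitem{CLY} J. G. Conlon, E. H. Lieb and H.-T. Yau, The $N^{7/5}$ law
for charged bosons, {\em Comm. Math. Phys.} 116 (1988).

\bibitem{FL} C. Fefferman and R. de la Llave, Relativistic stability of
matter I, {\em Rev. Mat. Iberoamericana} 2 (1986).

\bibitem{FS} C. Fefferman and L. A. Seco, Asymptotic neutrality of
large ions, {\em Comm. Math. Phys.} 128 (1990).

\bibitem{FKN} R. L. Frank, R. Killip and P. T. Nam, Nonexistence of
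large nuclei in the liquid drop model, {\em Lett. Math. Phys.} 106
(2016).

\bibitem{FNV} R. L. Frank, P. T. Nam and H. Van Den Bosch, The
ionization conjecture in Thomas--Fermi--Dirac--von Weizs\"acker theory,
{\em Comm. Pure Appl. Math.} 71 (2018).

\bibitem{GS} G. M. Graf and D. Schenker, On the molecular limit of
Coulomb gases, {\em Comm. Math. Phys.} 174 (1995).

\bibitem{HS} C. Hainzl and R. Seiringer, General decomposition of
radial functions on $\R^n$ and applications to $N$-body quantum
systems, {\em Lett. Math. Phys.} 61 (2002).

\bibitem{KM} H. Kn\"upfer and C. B. Muratov, On an isoperimetric
problem with a competing nonlocal term I: The planar case, {\em Comm.
Pure Appl. Math.} 66 (2013).

\bibitem{L76} E. H. Lieb, The stability of matter, {\em Rev. Mod.
Phys.} 48 (1976).

\bibitem{L81} E. H. Lieb, Thomas--Fermi and related theories of atoms
and molecules, {\em Rev. Mod. Phys.} 53 (1981).

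\bibitem{L81v} E. H. Lieb, Variational principle for many-fermion
systems, {\em Phys. Rev. Lett.} 46 (1981).

\bibitem{L84} E. H. Lieb, Bound on the maximum negative ionization of
atoms and molecules, {\em Phys. Rev. A} 29 (1984).

\bibitem{LSST} E. H. Lieb, I. M. Sigal, B. Simon and W. Thirring,
Approximate neutrality of large-$Z$ ions, {\em Comm. Math. Phys.} 116
(1988).

\bibitem{LS} E. H. Lieb and B. Simon, The Thomas--Fermi theory of
atoms, molecules and solids, {\em Adv. Math.} 23 (1977).

\bibitem{LT} E. H. Lieb and W. Thirring, Bound for the kinetic energy
of fermions which proves the stability of matter, {\em Phys. Rev.
Lett.} 35 (1975).

\bibitem{LO} J. Lu and F. Otto, Nonexistence of a minimizer for
Thomas--Fermi--Dirac--von Weizs\"acker model, {\em Comm. Pure Appl.
Math.} 67 (2014).

\bibitem{OAI} OpenAI, Uniform excess charge for Coulomb molecules and
the outer radius of neutral atoms, preprint, September 2026,
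\texttt{github.com/openai/math}.

\bibitem{Ray} Lord Rayleigh, On the equilibrium of liquid conducting
masses charged with electricity, {\em Phil. Mag.} 14 (1882).

\bibitem{Ru82} M. B. Ruskai, Absence of discrete spectrum in highly
negative ions II: Extension to fermions, {\em Comm. Math. Phys.} 85
(1982).

\bibitem{Ru89} M. B. Ruskai, Limits on stability of positive molecular
ions, {\em Lett. Math. Phys.} 18 (1989).

\bibitem{RS} M. B. Ruskai and J. P. Solovej, Asymptotic neutrality of
polyatomic molecules, in {\em Schr\"odinger operators}, Lecture Notes
in Physics 403, Springer, 1992.

\bibitem{SSS} L. A. Seco, I. M. Sigal and J. P. Solovej, Bound on the
ionization energy of large atoms, {\em Comm. Math. Phys.} 131 (1990).

\bibitem{Si} I. M. Sigal, Geometric methods in the quantum many-body
problem. Nonexistence of very negative ions, {\em Comm. Math. Phys.} 85
(1982).

\bibitem{So} J. P. Solovej, Asymptotic neutrality of diatomic
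molecules, {\em Comm. Math. Phys.} 130 (1990).

\bibitem{Wu} S. Wu, Uniform ionization bounds in molecular
Thomas--Fermi--Dirac--von Weizs\"acker theory, arXiv:2611.30418.

\bibitem{Zh} G. M. Zhislin, A study of the spectrum of the
Schr\"odinger operator for a system of several particles, {\em Trudy
Moskov. Mat. Obshch.} 9 (1960).

\end{thebibliography}

\end{document}
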